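\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\cc{{\mathbb C}}
\def\G{{\mathbb G}}
\def\cl{{\mathcal L}}
\def\ez{\varepsilon}
\def\lz{\lambda}
\def\kz{\kappa}
\def\dz{\delta}
\def\nz{\nabla}
\def\pa{\partial}
\def\vz{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{ess\,osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\Large\bf Failure of Gradient Estimates for the $p$-Laplace System\\
in Carnot Groups\footnotetext{2020 {\it Mathematics Subject Classification}.
35H20; 35J92; 35B65; 30L99; 53C17.
\endgraf{\it Key words and phrases.} $p$-Laplace system; gradient estimate;
Carnot group; H\"ormander vector fields; Uhlenbeck's theorem; curvature.}}
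\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}\small
\noindent{\bf Abstract.} Uhlenbeck's regularity theorem for the $p$-Laplace system
is shown to be false in Carnot groups. There is a group of step three on which, for
every large $p$, some complex-valued $p$-harmonic function is not locally Lipschitz.
For each $\ez>0$ there are examples that are not H\"older continuous with exponent
$\ez$ and whose horizontal gradient is not in $L^{(1+\ez)p}_{\rm loc}$. For an explicit
family of H\"ormander vector fields, the optimal H\"older exponent is determined
asymptotically: it is the one given by Morrey's embedding. Continuity of the gradient
also fails for a smooth, uniformly convex, radial integrand of quadratic growth.
\end{minipage}
\end{center}

\section{Introduction}
On a complete Riemannian manifold with non-negative Ricci curvature, a harmonic
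function on a ball $B_{2R}$ satisfies
\begin{equation}\label{CY}
\sup_{B_R}|\nz u|\le \frac CR\sup_{B_{2R}}|u|,
\end{equation}
by the work of Cheng and Yau \cite{cy}. The parabolic counterparts of \eqref{CY} are the
Li--Yau estimates \cite{ly}, that is, two-sided Gaussian bounds for the heat kernel and a
Gaussian upper bound for its gradient. A basic problem of analysis on metric spaces is to
decide how much geometry such estimates need.

Koskela, Rajala and Shanmugalingam \cite{krs} and Jiang \cite{ji} considered Ahlfors regular
spaces that support a Poincar\'e inequality and whose heat semigroup satisfies the curvature
condition
\begin{equation}\label{curv}
T_t(f^2)-(T_tf)^2\le (2t+ct^2)\,T_t(|Df|^2).
\end{equation}
On these spaces harmonic functions are locally Lipschitz \cite{krs}. Solutions of
$\Delta u=g$ satisfy Moser--Trudinger and Sobolev inequalities for the gradient, and have the
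Euclidean H\"older exponent \cite{ji}. Coulhon, Jiang, Koskela and Sikora \cite{cjks} later
showed that, on doubling Dirichlet spaces with a Poincar\'e inequality, \eqref{CY} is
equivalent to the gradient bound for the heat kernel. So the linear theory does not need an
actual lower curvature bound. The standard examples are Carnot groups. They are Ahlfors
regular, support a Poincar\'e inequality \cite{je}, and satisfy the Li--Yau estimates
\cite{sc} as well as \eqref{curv} with $Ct$ in place of $2t+ct^2$ \cite{me}.

It is natural to ask whether the same holds for the nonlinear theory. Its model is the
$p$-Poisson system $\dv(|\nz u|^{p-2}\nz u)=g$, where $u$ takes values in $\rr^N$. In
Euclidean space, for $g=0$ and $p\ge2$, solutions have H\"older continuous gradients. This is
due to Ural'tseva \cite{ur} for $N=1$ and to Uhlenbeck \cite{uh} for all $N$. Kuusi and
Mingione \cite{km} bounded $|\nz u|^{p-1}$ by the Riesz potential of $|g|$, which gives the
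analogues of all three estimates of \cite{ji}.

Let us turn to the sub-Riemannian setting. Let $X=(X_1,\dots,X_m)$ be divergence-free vector
fields satisfying H\"ormander's condition, for instance the generators of a Carnot group.
For $\sigma\in\{0,1\}$, consider
\begin{equation}\label{sys}
\sum_{i=1}^m X_i\Big((\sigma+|Xu|^2)^{\frac{p-2}2}X_iu\Big)=0,
\qquad |Xu|^2=\sum_{i=1}^m|X_iu|^2 .
\end{equation}
Weak solutions with $\sigma=0$ are called $p$-harmonic. Lipschitz and H\"older continuity
always refer to the Carnot--Carath\'eodory distance.

Real-valued solutions are H\"older continuous \cite{cdg}. H\"older continuity of their
gradients was proved by Zhong \cite{zh} and Mukherjee and Zhong \cite{mz} in the Heisenberg
groups, and by Citti and Mukherjee \cite{cm} for all vector fields of step two. Capogna
\cite{ca} treated equations of quadratic growth in every Carnot group. For systems much less is
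known. Capogna and Garofalo \cite{cg} proved partial regularity for quadratic growth in step
two. The analogue of Uhlenbeck's theorem is listed as an open problem, already for the
Heisenberg groups, by Capogna, Citti and Zhong \cite{ccz}. Mallick and Sil \cite{ms} identify
it as the ingredient needed to extend their gradient estimates to systems.

We show that Uhlenbeck's theorem does not extend to Carnot groups. Two components
suffice, so our solutions take values in $\cc=\rr^2$.

\begin{thm}\label{t1.1}
For every $\ez\in(0,1)$ there is $C_\ez>2$ with the following property. Let $\G$ be a free
Carnot group of rank $m\ge C_\ez$ and step at least three. Let $p\in[C_\ez,\infty)$ and
$\sigma\in\{0,1\}$. Then \eqref{sys} has a bounded complex-valued weak solution $u$ near the
identity such that, for every small ball $B$ centered at the identity,
$$|Xu|\notin L^{(1+\ez)p}(B).$$
In particular, $u$ is not locally Lipschitz. If $p\le m$, then also $u\notin C^{0,\ez}(B)$.
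\end{thm}

For $g=0$, the analogues of the estimates of \cite{ji} would put the gradient in every
$L^q_{\rm loc}$ and give every H\"older exponent below one. Hence all three of them fail for
the $p$-Poisson system in Carnot groups.

The examples come from an explicit family of vector fields. Write the points of $\rr^{n+4}$ as
$(x,y,z)\in\cc\times\rr^n\times\cc$, and let
\begin{equation}\label{X}
X=\big(\pa_{x_1},\pa_{x_2},\pa_{y_1},\dots,\pa_{y_n},P\pa_{z_1},P\pa_{z_2}\big),
\qquad P=|x|^2-|y|^2 .
\end{equation}
These fields satisfy H\"ormander's condition with step three. They are homogeneous for the
dilations $\dz_\rho(x,y,z)=(\rho x,\rho y,\rho^3z)$, and the homogeneous dimension is $Q=n+8$.
Put $D=\{|x|<1,\ |y|<1,\ |z|<1\}$ and $D_\rho=\dz_\rho D$.

\begin{thm}\label{t1.2}
For every $\ez\in(0,1)$ there is $n_\ez\ge4/\ez$ with the following property. Let $n\ge n_\ez$,
$p\in[\ez n,\infty)$, $\sigma\in\{0,1\}$ and
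\begin{equation}\label{lam}
\lz_0=1-(1-\ez)\min\Big\{1,\frac np\Big\}.
\end{equation}
Then the system \eqref{sys} for the fields \eqref{X} has a bounded complex-valued weak solution
$u$ in $D$ such that, for some $c>0$ and all $\rho\in(0,1]$,
$$\osc_{D_\rho}u\ge c\rho^{\lz_0}\qquad\text{and}\qquad
\int_{D_\rho}|Xu|^{\frac{Q}{1-\lz_0}}=\infty .$$
\end{thm}

The case $\sigma=1$ shows that the degeneracy of the $p$-Laplacian is not the cause.
Singularities occur even for uniformly elliptic systems with Uhlenbeck's structure.

\begin{thm}\label{t1.3}
There are a Carnot group of step three and a smooth non-decreasing function
$a:[0,\infty)\to[1,\infty)$, constant near $0$ and near $\infty$, such that
\begin{equation}\label{sysa}
\sum_i X_i\big(a(|Xu|^2)X_iu\big)=0
\end{equation}
has a bounded complex-valued weak solution whose horizontal gradient has no continuous
representative.
\end{thm}

Real-valued solutions of the same equation have H\"older continuous gradients by \cite{ca}. So do
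vector-valued solutions of its Euclidean version, by \cite{uh}.

Theorem \ref{t1.2} is asymptotically sharp. For the fields \eqref{X}, let $\gamma(n,p)$ be the
supremum of the $\gamma\in(0,1]$ such that all complex-valued $p$-harmonic functions are
locally $C^{0,\gamma}$. Set $\gamma(n,p)=0$ if there is no such $\gamma$.

\begin{cor}\label{c1.1}
For each $c>0$, uniformly in $p\ge cn$,
$$\lim_{n\to\infty}\frac{1-\gamma(n,p)}{\min\{1,Q/p\}}=1 .$$
\end{cor}

Thus, to leading order, solving the system gives no better H\"older exponent than having finite
energy. There are also consequences at large scales, one of them for a smooth manifold.

\begin{cor}\label{c1.2}
{\rm (i)} For every $\ez>0$ there are a Carnot group of step three, an exponent $p$, and a
non-constant entire complex-valued $p$-harmonic function $u$ with $|u|\le C(1+d(0,\cdot))^\ez$.

{\rm (ii)} There is a complete Riemannian manifold satisfying the Li--Yau estimates on which, for
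every large $p$, no constant $C$ makes \eqref{CY} valid for all balls and all complex-valued
$p$-harmonic functions.
\end{cor}

Our method needs step at least three, high dimension and large $p$. It does not decide the
problem in the Heisenberg groups, and it says nothing about real-valued solutions.

Let us describe the proof. We look for solutions $u=f\cdot(x/|x|)^k(z/|z|)^l$ with $f$ real. Then
$|Xu|^2=|Xf|^2+Vf^2$, where $V=k^2/|x|^2+l^2P^2/|z|^2$, and $f$ solves a scalar equation with a
comparison principle. It is therefore enough to find a non-negative, non-zero subsolution that is
homogeneous of degree less than one. For $p=2$ the potential $V$ only absorbs. For $p>2$ it also
enters the coefficient $|Xu|^{p-2}$, and when $1\ll k^2+l^2\ll p$ its main effect is a drift
$\frac p2\nz\log V$. The variable $y\in\rr^n$ contributes a second drift, of size
$n\nz\log|y|$. Since $V$ \emph{decreases} in $|y|$ on $\{|y|<|x|\}$, the sum of the two drifts can
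be made almost tangent to an orbit of the dilations. The subsolution lives in a thin cone around
that orbit.

Equivariant and homogeneous maps underlie the Euclidean counterexamples of De Giorgi \cite{dg},
Ne\v cas \cite{ne} and \v Sver\'ak and Yan \cite{sy}, whose integrands are necessarily not functions of
$|\nz u|$ alone. Our ansatz is the usual one for vortices. Comparison with homogeneous functions
on cones is a standard tool for the scalar $p$-Laplacian; see Tolksdorf \cite{to}. The new
point is the balance of the two drifts.

Section 2 introduces the function spaces and the groups. Section 3 reduces the system to an
auxiliary scalar equation, and Section 4 constructs its subsolutions. The main results are proved
in Section 5.

The letters $C,c$ denote positive constants that may change from line to line. Integrals are taken
with respect to Lebesgue measure, and a dot between elements of $\cc^m$ is the real inner
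product. A function $f$ has \emph{degree} $\lz$ if $f\circ\dz_\rho=\rho^\lz f$ for all $\rho>0$. A
\emph{cone} is a set invariant under all $\dz_\rho$.

\section{Preliminaries}
In this section we fix the notion of solution and explain how to pass from \eqref{X} to Carnot
groups.

\subsection{Sobolev spaces and weak solutions}
For an open set $\Omega$, let $W^{1,q}_X(\Omega)$ be the space of $u\in L^q(\Omega;\cc)$ whose
distributional derivatives $X_iu$ lie in $L^q$. Let $W^{1,q}_{X,0}(\Omega)$ be the closure of
$C_c^\infty(\Omega;\cc)$ in this space. It contains all compactly supported elements of
$W^{1,q}_X(\Omega)$, and the usual product, chain and truncation rules hold; see \cite{gn}. For the
fields \eqref{X}, integration in $x_1$ gives
\begin{equation}\label{poin}
\|w\|_{L^q(D)}\le 2\|Xw\|_{L^q(D)},\qquad w\in W^{1,q}_{X,0}(D).
\end{equation}

We treat \eqref{sys} and \eqref{sysa} together. Call $(a,q)$ \emph{admissible} in either of the
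following cases:
\begin{itemize}
\item[(a)] $a(H)=(\sigma+H)^{(p-2)/2}$ with $\sigma\in\{0,1\}$, and $q=p>2$;
\item[(b)] $a$ is as in Theorem \ref{t1.3}, and $q=2$.
\end{itemize}
Then $A(Z)=a(|Z|^2)Z$ is of class $C^1$. It is the gradient of the strictly convex function
$F(Z)=\frac12\int_0^{|Z|^2}a$, which satisfies $c|Z|^q\le F(Z)\le C(1+|Z|^q)$. A \emph{weak solution}
of \eqref{sysa} in $\Omega$ is a function $u$, locally in $W^{1,q}_X$, such that
$\int A(Xu)\cdot X\phi=0$ for all $\phi\in C_c^\infty(\Omega;\cc)$. We write $\dv S=\sum_iX_iS_i$.

For the fields \eqref{X}, the theorem of Nagel, Stein and Wainger \cite{nsw} gives
$|B_\rho|\ge c(\rho/R)^Q|B_R|$ for concentric balls with $\rho\le R$, locally uniformly. Together with
the Poincar\'e inequality \cite{je}, this yields Morrey's embedding \cite[Theorem 5.1]{hk}:
\begin{equation}\label{morrey}
W^{1,p}_X(\Omega)\hookrightarrow C^{0,1-Q/p}_{\rm loc}(\Omega),\qquad p>Q .
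\end{equation}

\subsection{Lifting to Carnot groups}
Write $\xi=(x,y)\in\rr^{n+2}$. Let $\G_n=\rr^{n+2}\times\cc\times\cc^{n+2}\times\cc$, with the product
of $(\xi,\alpha,\beta,z)$ and $(\xi',\alpha',\beta',z')$ defined as
$$\Big(\xi+\xi',\ \alpha+\alpha',\ \beta+\beta'+\xi\alpha',\
z+z'+\sum_i\pa_iP(\xi)\beta'_i+P(\xi)\alpha'\Big).$$
Since $P$ is a quadratic form, this is a group law. Lebesgue measure is a Haar measure, and a basis
of left-invariant vector fields is
\begin{equation}\label{basis}
\pa_{\xi_i},\quad \pa_{\alpha_j}+\sum_i\xi_i\pa_{\beta_{ij}}+P\pa_{z_j};\qquad
\pa_{\beta_{ij}}+\pa_iP\,\pa_{z_j};\qquad \pa_{z_j}.
\end{equation}
Here $1\le i\le n+2$, and $j=1,2$ refers to real and imaginary parts. The three groups of fields
separated by semicolons form a stratification. So $\G_n$ is a Carnot group of rank $n+4$ and step
three. The projection $(\xi,\alpha,\beta,z)\mapsto(\xi,z)$ maps its generators to the fields \eqref{X}.

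\begin{lem}\label{l2.1}
Let $\G$ be $\G_n$, or a free Carnot group of rank at least $n+4$ and step at least three. There
are global coordinates $\G=\rr^{n+4}\times\rr^{d}$, centered at the identity, such that Haar
measure is Lebesgue measure and the projection $\pi:\G\to\rr^{n+4}$ commutes with dilations.
If $u$ is a weak solution of \eqref{sysa} in $\Omega$ for the fields \eqref{X}, then $u\circ\pi$ is a
weak solution of \eqref{sysa} in $\pi^{-1}(\Omega)$. Its horizontal gradient is $(Xu)\circ\pi$,
completed by zeros.
\end{lem}
\begin{proof}
For $\G_n$ take the coordinates above. If $\G$ is free, map its first $n+4$ generators to those of
$\G_n$ and the others to $0$. This defines a surjective homomorphism that commutes with dilations and
is linear in exponential coordinates. Hence $\G$ is, as a measured manifold, a product of $\G_n$ and a
Euclidean space, which gives the coordinates.

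In both cases the generators have the form $\widetilde X_i=X_i+R_i$, where $R_i$ is tangent to the
fibers of $\pi$ and $X_i=0$ for $i>n+4$. The fields $\widetilde X_i$ and $X_i$ are divergence-free, so
$R_i$ is too. Therefore $\int_{\rr^d}\widetilde X_i\phi=X_i\int_{\rr^d}\phi$ for every test function
$\phi$. The remaining assertions follow from Fubini's theorem.
\end{proof}

\section{The $p$-Laplace system}
In Sections 3 and 4, $X$ denotes the fields \eqref{X}. Fix integers $k,l\ge1$. Outside the set
$S=\{x=0\}\cup\{z=0\}$, define
$$\Theta=\Big(\frac{x}{|x|}\Big)^k\Big(\frac z{|z|}\Big)^l,\qquad
V=|X\Theta|^2=\frac{k^2}{|x|^2}+\frac{l^2P^2}{|z|^2}.$$
Call a real function \emph{invariant} if it depends only on $(|x|,y,|z|)$. We have
$\sum_iX_i^2\Theta=-V\Theta$, and $\sum_iX_ig\,X_i\Theta=0$ for every invariant $g$. Hence, for a smooth
invariant $f$, off $S$,
\begin{equation}\label{H}
H:=|X(f\Theta)|^2=|Xf|^2+Vf^2,
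\end{equation}
and, where $f\neq0$,
\begin{equation}\label{red}
\dv A\big(X(f\Theta)\big)=\big[\dv\big(a(H)Xf\big)-a(H)Vf\big]\Theta .
\end{equation}

The goal of this section is the following comparison theorem. Some care is needed because $S$
has positive capacity when $q>2$, and we need a solution across $S$.

\begin{thm}\label{t3.1}
Let $(a,q)$ be admissible, and let $\lz\in(0,1]$ satisfy $q(1-\lz)<Q$. Let $f_0\ge0$ be invariant, of
degree $\lz$ and smooth on $\rr^{n+4}\setminus\{0\}$, with support meeting $S$ only at the origin. Put
$H_0=|Xf_0|^2+Vf_0^2$, and suppose that
\begin{equation}\label{sub}
\dv\big(a(H_0)Xf_0\big)-a(H_0)Vf_0\ge0\qquad\text{in } D\cap\{f_0>0\}.
\end{equation}
Then $u_0=f_0\Theta$ belongs to $W^{1,q}_X(D)$. The minimizer $u$ of $\int_DF(Xu)$ in
$u_0+W^{1,q}_{X,0}(D)$ is a bounded weak solution of \eqref{sysa} in $D$, and $u=f\Theta$ with $f$
invariant and $f\ge f_0$ almost everywhere.
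\end{thm}
\begin{proof}
Fix a smooth $\chi$ with $0\le\chi\le1$ that vanishes near the origin and equals $1$ outside
$D_{1/2}$. Put $\chi_\rho=\chi\circ\dz_{1/\rho}$, so that $|X\chi_\rho|\le C/\rho$.

\emph{Step 1: existence.} The function $u_0$ is smooth off the origin, and $Xu_0$ has degree
$\lz-1$. Since $q(1-\lz)<Q$, we have $Xu_0\in L^q(D)$ and $\|u_0X\chi_\rho\|_{L^q}\to0$ as $\rho\to0$.
So $u_0\in W^{1,q}_X(D)$. By \eqref{poin} and strict convexity, there is a unique minimizer $u$, and
\begin{equation}\label{EL}
\int_DA(Xu)\cdot X\phi=0,\qquad \phi\in W^{1,q}_{X,0}(D).
\end{equation}
Composition with the nearest-point projection onto the disc of radius $\sup_Df_0$ preserves the
class $u_0+W^{1,q}_{X,0}(D)$ and does not increase the energy. By uniqueness, $|u|\le\sup_Df_0$.

\emph{Step 2: symmetry.} The maps that send a function $w$ to
$$e^{-i(k\theta+l\theta')}w(e^{i\theta}x,y,e^{i\theta'}z)\quad(\theta,\theta'\in\rr)
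\qquad\text{or to}\qquad \overline{w(\bar x,y,\bar z)}$$
generate a compact group of real-linear isometries of $W^{1,q}_X(D)$. They preserve the energy and
$C_c^\infty(D;\cc)$. A function $w$ is fixed by this group exactly when $w\overline\Theta$ is real and
invariant. Since $u_0$ is fixed, uniqueness gives $u=f\Theta$ with $f$ invariant.

\emph{Step 3: a test function.} We claim that $\phi=(f_0-f)_+\Theta$ lies in $W^{1,q}_{X,0}(D)$.
Take $w_j\in C_c^\infty(D;\cc)$ converging to $u_0-u$ in $W^{1,q}_X(D)$. After averaging over the group,
we may assume that $w_j=g_j\Theta$ with $g_j$ invariant. As $k,l\ge1$, the symmetry forces $w_j=0$ on
$S$.

Set $\phi_j=(g_j)_+\Theta$ off $S$ and $\phi_j=0$ on $S$. This function is continuous, and it is
locally Lipschitz off $S$. At almost every point its differential is either that of $w_j$ or zero.
Since $S$ is a union of two subspaces of codimension two, $\phi_j$ is Lipschitz in the Euclidean sense.
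It has compact support in $D$, satisfies $|X\phi_j|\le|Xw_j|$, and tends to $\phi$ in $L^q$. Therefore
$\phi_j\to\phi$ weakly in $W^{1,q}_{X,0}(D)$, which proves the claim. The truncation rule, applied off
$S$, gives
\begin{equation}\label{Xphi}
X\phi={\bf 1}_{\{f_0>f\}}X(u_0-u)\quad\text{a.e.}
\end{equation}

\emph{Step 4: comparison.} The field $A(Xu_0)$ is of class $C^1$ off the origin. By \eqref{red},
\eqref{sub} and continuity, $\phi_j\cdot\dv A(Xu_0)\ge0$ in $D\setminus\{0\}$. Moreover,
$|\phi_j|\le C_j\rho$ on $D_\rho$, because $\phi_j(0)=0$. Integrating by parts against $\chi_\rho\phi_j$,
we get
$$\int_D\chi_\rho\,A(Xu_0)\cdot X\phi_j\le\int_D|A(Xu_0)||\phi_j||X\chi_\rho|
\le CC_j\int_{D_\rho}|A(Xu_0)| .$$
Let $\rho\to0$ and then $j\to\infty$. Since $A(Xu_0)\in L^{q/(q-1)}(D)$, we obtain
$\int_DA(Xu_0)\cdot X\phi\le0$. Together with \eqref{EL} and \eqref{Xphi}, this gives
$$\int_{\{f_0>f\}}\big(A(Xu_0)-A(Xu)\big)\cdot(Xu_0-Xu)\le0 .$$
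As $A$ is strictly monotone, $X\phi=0$. By \eqref{poin}, $\phi=0$, that is, $f\ge f_0$.
\end{proof}

\section{The auxiliary equation}
We now construct subsolutions that depend only on $r=|x|$, $s=|y|$ and $t=|z|$. Let
$$M=\{(r,s,t):\ r>s>0,\ t>0\},\qquad P=r^2-s^2,\qquad \tau=t/P .$$
Give $M$ the Riemannian metric for which $\pa_r,\pa_s,P\pa_t$ is an orthonormal frame, and write
vectors in this frame. Thus
$$\nz f=(\pa_rf,\pa_sf,P\pa_tf),\qquad Xf\cdot Xg=\nz f\cdot\nz g,\qquad
V=\frac{k^2}{r^2}+\frac{l^2}{\tau^2}.$$
The dilations are generated by
$$E=r\pa_r+s\pa_s+3t\pa_t=(r,s,3\tau).$$
The function $\varrho=|E|=(r^2+s^2+9\tau^2)^{1/2}$ has degree one, so each orbit of the dilations meets
the surface $\Sigma=\{\varrho=1\}$ exactly once. Let $\Pi$ be the orthogonal projection onto $E^\perp$.
We have
$$\sum_iX_i^2f=\Delta'f+\frac{n-1}s\pa_sf,\qquad
\Delta'=\pa_r^2+\frac1r\pa_r+\pa_s^2+P^2\Big(\pa_t^2+\frac1t\pa_t\Big).$$
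Note that $M$, $E$, $\Sigma$ and $\Delta'$ do not depend on $n$ or $p$.

For $f>0$ and $H$ as in \eqref{H}, define
$$\cl_pf=\Delta'f+\frac{n-1}s\pa_sf-Vf+\frac{p-2}2\,\nz f\cdot\nz\log H .$$
If $f$ has degree $\lz$, then $\cl_pf$ has degree $\lz-2$. Also $\cl_p(Tf)=T\cl_pf$ for $T>0$. For
$p>2$, the expression in \eqref{sub} is
\begin{equation}\label{mix}
\dv\big(a(H)Xf\big)-a(H)Vf=a(H)\big[(1-\vartheta(H))\cl_2f+\vartheta(H)\cl_pf\big],
\end{equation}
where $\vartheta(H)=\frac{2Ha'(H)}{(p-2)a(H)}$. The goal of this section is the following result.

\begin{thm}\label{t4.1}
For every $\ez\in(0,1)$ there is $n_\ez\ge4/\ez$ with the following property. Let $n\ge n_\ez$,
$p\ge\ez n$ and $\lz\in[\lz_0,1]$, with $\lz_0$ as in \eqref{lam}. Then there are integers $k,l\ge1$, a
non-empty open cone $\Gamma\subset M$ with $\Gamma\cap\Sigma$ relatively compact in $\Sigma$, and a
function $f\in C^\infty(M)$ of degree $\lz$, positive in $\Gamma$ and zero outside, such that:

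{\rm (i)} $\cl_pf>0$ in $\Gamma$;

{\rm (ii)} the set $K_0=\{\zeta\in\Gamma\cap\Sigma:\ \cl_2f(\zeta)\le0\}$ is compact.
\end{thm}

We will take $(k,l)=\omega(k_0,l_0)$, where $k_0,l_0$ are fixed positive integers and $\omega$ is a
large integer. Then
$$V=\omega^2V_0,\qquad V_0=\frac{k_0^2}{r^2}+\frac{l_0^2}{\tau^2}.$$
For $h\in[0,1]$ and $\kz\ge0$, put
$$\psi_{h,\kz}=\tfrac12\log\big(V_0+h\varrho^{-2}\big)+\kz\log s,\qquad b_{h,\kz}=\Pi\nz\psi_{h,\kz}.$$
The field $b_{h,\kz}$ is the part of the drift that is transversal to the dilations. It is smooth in
the point and in $(h,\kz)$. Since $E\psi_{h,\kz}=\kz-1$,
\begin{equation}\label{psi}
\nz\psi_{h,\kz}=(\kz-1)E+b_{h,\kz}\qquad\text{on }\Sigma .
\end{equation}

The next proposition reduces the problem to the size of $b_{h,\kz}$ at a single point.

\begin{prop}\label{p4.1}
Fix $\ez\in(0,1)$, positive integers $k_0,l_0$, and a compact set $K\subset\Sigma$. There are constants
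$\omega_0,C_0\ge1$, depending only on these data, with the following property. Let $\zeta\in K$, let
$\omega\ge\omega_0$ be an integer, and let $\lz\in[\ez,1]$, $p>2$ and
$$\kz=\frac{n-1}{p-2}\le\frac2\ez,\qquad h=\frac{\lz^2}{\omega^2}.$$
If
\begin{equation}\label{crit}
(p-2)\Big[\lz(\lz+\kz-1)-|b_{h,\kz}(\zeta)|^2\Big]>C_0\,\omega^2,
\end{equation}
then the conclusion of Theorem \ref{t4.1} holds with $(k,l)=\omega(k_0,l_0)$.
\end{prop}
\begin{proof}
All constants in this proof depend only on $\ez,k_0,l_0,K$. In particular, they do not depend on
$\zeta,\omega,\lz,n,p$. Write $\psi=\psi_{h,\kz}$ and $b=b_{h,\kz}$.

\emph{Step 1: the function $f$.} The map $(s/r,t/r^3)$ has degree zero and restricts to a
diffeomorphism of $\Sigma$ onto $(0,1)\times(0,\infty)$. Let $\theta=(\theta_1,\theta_2)$ be this map minus
its value at $\zeta$. At each point, $\nz\theta_1,\nz\theta_2$ is a basis of $E^\perp$. So there are
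numbers $c_1,c_2$, bounded uniformly for $\zeta\in K$, such that
$$\Phi_0=\log r+c_1\theta_1+c_2\theta_2\qquad\text{satisfies}\qquad\Pi\nz\Phi_0(\zeta)=0 .$$
On the part of $\Sigma$ where $|\theta|$ is less than a small constant, we then have
\begin{equation}\label{near}
|\Pi\nz\Phi_0|\le C|\theta|,\qquad |b-b(\zeta)|\le C|\theta|,\qquad
|\theta_1\nz\theta_1+\theta_2\nz\theta_2|\ge c|\theta| .
\end{equation}
For a small $\theta_*\in(0,1)$, let $\Gamma=\{|\theta|<\theta_*\}$. On $\Gamma$, define
$$\eta=\theta_*^2-|\theta|^2,\qquad \vz=\lz\Big(\Phi_0-\frac1\eta\Big),\qquad f=e^\vz,$$
and put $f=0$ elsewhere. Then $f$ is smooth on $M$ and has degree $\lz$. Since $E\vz=\lz$,
\begin{equation}\label{v}
\nz\vz=\frac{\lz E}{\varrho^2}+v,\qquad
v:=\Pi\nz\vz=\lz\Big(\Pi\nz\Phi_0-\frac{2}{\eta^2}(\theta_1\nz\theta_1+\theta_2\nz\theta_2)\Big).
\end{equation}

From now on all estimates are on $\Gamma\cap\Sigma$. We have $\eta^{-2}\ge\theta_*^{-4}$ and $\lz\ge\ez$.
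By \eqref{near}, we can fix $\theta_*$ so small that
\begin{equation}\label{vlarge}
|v|\ge c\,\eta^{-2}|\theta|\qquad\text{and}\qquad |b-b(\zeta)|\le\tfrac14|v| .
\end{equation}
Considering separately $|\theta|\le\theta_*/2$ and $|\theta|>\theta_*/2$, we get $\eta^{-2}\le C(1+|v|)$.
In particular, $|v|\to\infty$ at the boundary of $\Gamma\cap\Sigma$. The first and second derivatives of
$\vz$ are bounded by $C\eta^{-3}$. Hence
\begin{equation}\label{second}
|\Delta'\vz|\le C(1+|v|)^{3/2},\qquad \big|\nz|v|^2\big|\le C|v|(1+|v|)^{3/2}.
\end{equation}

\emph{Step 2: the operator.} Let $W=V+\lz^2\varrho^{-2}=\omega^2(V_0+h\varrho^{-2})$, and put
$R=\log(1+|v|^2/W)$. By \eqref{v}, throughout $\Gamma$,
$$H=f^2\big(V+|\nz\vz|^2\big)=f^2\big(W+|v|^2\big),\qquad \log H=2\vz+\log W+R .$$
Moreover, $(n-1)\pa_s\vz/s=(p-2)\kz\,\nz\vz\cdot\nz\log s$. Therefore
\begin{equation}\label{Lp}
\frac{\cl_pf}{f}=\Delta'\vz+|\nz\vz|^2-V+(p-2)\,\nz\vz\cdot\nz\big(\vz+\psi+\tfrac12R\big).
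\end{equation}
The function $R$ has degree zero, so $\nz R\perp E$. By \eqref{psi} and \eqref{v}, on $\Gamma\cap\Sigma$,
\begin{equation}\label{main}
\nz\vz\cdot\nz\big(\vz+\psi+\tfrac12R\big)=\lz(\lz+\kz-1)+|v|^2+v\cdot b+\tfrac12v\cdot\nz R .
\end{equation}

\emph{Step 3: the estimates.} By \eqref{vlarge},
$$v\cdot b\ge-|v||b(\zeta)|-\tfrac14|v|^2\ge-|b(\zeta)|^2-\tfrac12|v|^2 .$$
On $\Gamma\cap\Sigma$ we have $W\ge\omega^2$ and $|\nz\log W|\le C$. By \eqref{second},
$$|\nz R|\le\frac{\big|\nz|v|^2\big|+|v|^2|\nz\log W|}{W+|v|^2}
\le C|v|\frac{(1+|v|)^{3/2}}{\omega^2+|v|^2}\le C\omega^{-1/2}|v| .$$
Choose $\omega_0$ so that $|\nz R|\le|v|$ for $\omega\ge\omega_0$. Then the right-hand side of \eqref{main}
is at least $\lz(\lz+\kz-1)-|b(\zeta)|^2$. Finally, by \eqref{second},
\begin{equation}\label{low}
\Delta'\vz+|\nz\vz|^2-V\ge|v|^2-C(1+|v|)^{3/2}-C\omega^2\ge\tfrac12|v|^2-C_0\omega^2
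\end{equation}
for a suitable $C_0$. Inserting these bounds into \eqref{Lp} and using \eqref{crit}, we get $\cl_pf>0$
on $\Gamma\cap\Sigma$. By homogeneity, (i) holds.

By \eqref{low}, we also have $\cl_2f/f\ge\frac12|v|^2-C_0\omega^2-Cn(1+|v|)$. This tends to $+\infty$ at
the boundary of $\Gamma\cap\Sigma$, which proves (ii).
\end{proof}

It remains to find points where $b_{h,\kz}$ is small. Here the form of $P$ is decisive.

\begin{lem}\label{l4.1}
{\rm (i)} For every $\kz\ge0$ and $\ez'>0$, there are positive integers $k_0,l_0$ and a point
$\zeta\in\Sigma$ such that $|b_{0,\kz}(\zeta)|<\ez'$.

{\rm (ii)} Let $(k_0,l_0)=(6,1)$. There are $h_0>0$ and a continuous curve
$[0,h_0]\ni h\mapsto\zeta_h\in\Sigma$ such that $b_{h,0}(\zeta_h)=0$.
\end{lem}
\begin{proof}
Use $(P,\tau)$ as coordinates on $\Sigma$. They range over $\{P>0,\ \tau>0,\ P+9\tau^2<1\}$, and
$$r^2=\tfrac12(1-9\tau^2+P),\qquad s^2=\tfrac12(1-9\tau^2-P).$$
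At points of $\Sigma$ we have
$$\nz\log\tau=\Big(-\frac{2r}P,\frac{2s}P,\frac1\tau\Big),\qquad
\nz\log\varrho=(r,s,0)+9\tau^2\nz\log\tau,$$
and
$$\nz\psi_{h,\kz}=-\frac{k_0^2r^{-2}\nz\log r+l_0^2\tau^{-2}\nz\log\tau+h\nz\log\varrho}{V_0+h}
+\kz\nz\log s .$$
Put $\mu=(l_0^2\tau^{-2}+9h\tau^2)/(V_0+h)$. By \eqref{psi}, the last two components of
$b_{h,\kz}=(b^1,b^2,b^3)$ are
\begin{equation}\label{b}
b^2=-\frac{2\mu s}P-\frac{hs}{V_0+h}+\frac\kz s+(1-\kz)s,\qquad
b^3=-\frac\mu\tau+3(1-\kz)\tau .
\end{equation}
Since $b_{h,\kz}\perp E$, the first one is $b^1=-(sb^2+3\tau b^3)/r$.

(i) Let $h=0$, and first allow $k_0,l_0$ to be positive reals. At a given point of $\Sigma$, $\mu$ depends
only on $l_0/k_0$ and takes every value in $(0,1)$. For small $\tau$, take $P=2\tau^2/(1+\kz)$ and choose
$l_0/k_0$ so that $\mu=\tau^2$. Then
$$b^2=\kz\Big(\frac1s-2s\Big),\qquad b^3=(2-3\kz)\tau .$$
As $\tau\to0$, both $r^2$ and $s^2$ tend to $1/2$, so $b_{0,\kz}\to0$. Fix $\tau$ with $|b_{0,\kz}|<\ez'$.
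Keeping the point fixed, replace $l_0/k_0$ by a nearby rational number.

(ii) For $\kz=0$, \eqref{b} shows that $b_{h,0}=0$ is equivalent to
$$G_1:=P\Big(1-\frac h{V_0+h}\Big)-6\tau^2=0,\qquad G_2:=\mu-3\tau^2=0 .$$
Let $h=0$. Then $\pa_PG_1=1$, and $G_1=0$ is the curve $P=6\tau^2$, $0<\tau^2<1/15$. On this curve
$r^2=(1-3\tau^2)/2$, so
$$G_2=\frac{r^2}{r^2+36\tau^2}-3\tau^2=\frac{1-3\tau^2}{1+69\tau^2}-3\tau^2 .$$
This function of $\tau$ has negative derivative. Its limits at the two ends of the curve are $1$ and
$\frac17-\frac15<0$. So $(G_1,G_2)$ has a zero $\zeta_0\in\Sigma$ at which its Jacobian in $(P,\tau)$ is
invertible. The implicit function theorem gives the curve $\zeta_h$.
\end{proof}

\begin{rem}\rm
In Euclidean space, where $P=1$ and $E=(r,s,t)$, the same computation gives
$\nz\psi_{0,\kz}=(-(1-\mu)/r,\kz/s,-\mu/t)$. By the Cauchy--Schwarz inequality,
$|\nz\psi_{0,\kz}|\ge1+\kz$ on $\Sigma$, and so $|b_{0,\kz}|^2\ge4\kz$. Since
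$\lz(\lz+\kz-1)\le\kz$ for $\lz\in(0,1]$, the construction breaks down there, as Uhlenbeck's theorem
requires.
\end{rem}

\begin{proof}[{\bf Proof of Theorem \ref{t4.1}}]
Let $n\ge4/\ez$, so that $p\ge4$. Put $\nu=n/p\le1/\ez$ and $\kz=(n-1)/(p-2)$. Then
$$(1-\ez/2)\nu\le\kz\le2\nu\le2/\ez,\qquad \ez\le\lz\le1,\qquad 1-\lz\le(1-\ez)\min\{1,\nu\}.$$
Consequently,
\begin{equation}\label{gain}
\lz(\lz+\kz-1)\ge\frac{\ez^2}2\min\{1,\nu\}.
\end{equation}

We claim that there is a finite list of data $(k_0,l_0,K,\zeta,\omega)$ as in Proposition \ref{p4.1},
depending only on $\ez$, such that for all $n,p,\lz$ as above some entry of the list satisfies
\begin{equation}\label{loss}
|b_{\lz^2/\omega^2,\kz}(\zeta)|^2\le\frac{\ez^2}4\min\{1,\nu\}.
\end{equation}

For small $\nu$ we use Lemma \ref{l4.1} (ii). Take $(k_0,l_0)=(6,1)$ and $K=\{\zeta_h:0\le h\le h_0\}$. Fix
an integer $\omega\ge\omega_0$ with $\omega^{-2}\le h_0$, and let $\zeta=\zeta_{\omega^{-2}}$. Since
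$b_{\omega^{-2},0}(\zeta)=0$, there is a constant $C_1$ such that
$$|b_{\lz^2/\omega^2,\kz}(\zeta)|\le C_1(1-\lz+\kz)\le3C_1\nu .$$
This gives \eqref{loss} whenever $\nu\le\nu_0:=\min\{1,\ez^2/(36C_1^2)\}$.

For $\nu>\nu_0$ we use Lemma \ref{l4.1} (i). Given $\kz'\in[0,2/\ez]$, choose $k_0,l_0,\zeta$ with
$|b_{0,\kz'}(\zeta)|^2<\ez^2\nu_0/4$, and let $K=\{\zeta\}$. By continuity, there are an integer
$\omega\ge\omega_0$ and a neighborhood $I$ of $\kz'$ such that $|b_{h,\kz}(\zeta)|^2<\ez^2\nu_0/4$ for
all $h\in[0,\omega^{-2}]$ and $\kz\in I$. Finitely many such $I$ cover $[0,2/\ez]$. This proves the claim.

By \eqref{gain} and \eqref{loss}, the left-hand side of \eqref{crit} is at least
$$\frac{\ez^2}4(p-2)\min\{1,\nu\}\ge\frac{\ez^2}8\min\{p,n\}\ge\frac{\ez^3n}8 .$$
Choose $n_\ez\ge4/\ez$ so that $\ez^3n_\ez/8$ exceeds $C_0\omega^2$ for every entry of the list. Then
Proposition \ref{p4.1} applies whenever $n\ge n_\ez$, and the theorem follows.
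\end{proof}

\section{Proofs of the main results}
We regard the function of Theorem \ref{t4.1} as a function on $\rr^{n+4}$, extended by zero, and
denote it by $f_*$. Since $\Gamma\cap\Sigma$ is relatively compact in $\Sigma$, $f_*$ is smooth off the
origin and its support meets $S$ only at the origin. Moreover, $\varrho$ is bounded on $\Gamma\cap D$.

\begin{proof}[{\bf Proof of Theorem \ref{t1.2}}]
Apply Theorem \ref{t4.1} with $\lz=\lz_0$, and let $a(H)=(\sigma+H)^{(p-2)/2}$. Note that
$p(1-\lz_0)\le n<Q$. We check that $f_0=Tf_*$ satisfies \eqref{sub} for large $T$.

If $\sigma=0$, then $\vartheta=1$ in \eqref{mix}, and \eqref{sub} follows from Theorem \ref{t4.1} (i). Let
$\sigma=1$, so that $\vartheta(H)=H/(1+H)$. In $\Gamma$, outside the cone over $K_0$, both $\cl_2f_0$ and
$\cl_pf_0$ are positive. On the cone over $K_0$ we have $|\cl_2f_0|\le C\cl_pf_0$, by compactness and
homogeneity. On the part of this cone inside $D$ we also have
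$H_0\ge cT^2\varrho^{2\lz_0-2}\ge c'T^2$. The constants do not depend on $T$. So the bracket in
\eqref{mix} is positive once $c'T^2>C$.

Theorem \ref{t3.1} now gives a bounded weak solution $u=f\Theta$ with $f\ge f_0$. Let
$\Gamma'\subset\rr^{n+4}$ be the cone determined by a non-empty open, relatively compact subset of
$\Gamma\cap\Sigma$. Almost everywhere in $\Gamma'\cap D$,
\begin{equation}\label{lower}
|u|\ge c|x|^{\lz_0},\qquad |Xu|\ge|\nz_xu|\ge\frac{kf}{|x|}\ge c|x|^{\lz_0-1}.
\end{equation}
The rotation $z\mapsto e^{i\pi/l}z$ preserves $D_\rho$ and changes the sign of $u$. So the first
inequality gives $\osc_{D_\rho}u\ge c\rho^{\lz_0}$. By the second, the integral of $|Xu|^{Q/(1-\lz_0)}$
over $D_\rho$ is at least $c\int_{\Gamma'\cap D_\rho}|x|^{-Q}$. This is infinite, because by scaling all
the sets $\Gamma'\cap(D_{2^{-j}\rho}\setminus D_{2^{-j-1}\rho})$ contribute the same positive amount.
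\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t1.1}}]
Let $n=\min\{m-4,\lfloor p\rfloor\}$. If $C_\ez$ is large, Theorem \ref{t1.2} applies with $\ez/4$ in
place of $\ez$. We have $1-\lz_0=(1-\ez/4)n/p$, and, for large $C_\ez$,
$$\frac Q{1-\lz_0}=\frac{1+8/n}{1-\ez/4}\,p\le(1+\ez)p .$$
If $p\le m$, then $n\ge p-4$, and so $\lz_0\le\ez/4+4/p<\ez$.

Lift the solution to $\G$ by Lemma \ref{l2.1}. Every ball about the identity contains a product
neighborhood of the origin, so the gradient of the lift is not in $L^{(1+\ez)p}$ there. The projection
of the ball of radius $\rho$ contains $D_{c\rho}$, so the oscillation of the lift on this ball is at least
$c\rho^{\lz_0}$. This proves both assertions.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t1.3}}]
Apply Theorem \ref{t4.1} with $\ez=1/2$, $p=n$ large and $\lz=1$, and let $f_0=f_*$. Now $H_0$ has degree
zero. On the cone over $K_0$ it therefore takes values in a compact interval $J\subset(0,\infty)$. Choose
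$\vartheta\in C_c^\infty(0,\infty)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $J$, and define
$$a(H)=\exp\Big(\frac{p-2}2\int_0^H\vartheta(H')\frac{dH'}{H'}\Big).$$
This function has the required properties, and \eqref{mix} holds with this $\vartheta$. At each point of
$\Gamma$, either $\vartheta(H_0)=1$ or $\cl_2f_0>0$. Hence \eqref{sub} holds.

Theorem \ref{t3.1}, with $q=2$, gives a bounded weak solution $u$. As in \eqref{lower}, $|\nz_xu|\ge c$
almost everywhere in $\Gamma'\cap D$. The rotation $z\mapsto e^{i\pi/l}z$ changes the sign of $\nz_xu$.
Thus $\osc_{D_\rho}Xu\ge2c$ for all $\rho\in(0,1]$. It remains to lift $u$ to $\G_n$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{c1.1}}]
By \eqref{morrey}, $1-\gamma(n,p)\le\min\{1,Q/p\}$. The diameter of $D_\rho$ is at most $C\rho$. Hence
Theorem \ref{t1.2} gives $1-\gamma(n,p)\ge(1-\ez)\min\{1,n/p\}$ whenever $\ez<\min\{c,1\}$, $n\ge n_\ez$
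and $p\ge cn$. Since $Q/n\to1$, the assertion follows.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{c1.2}}]
(i) We may assume $\ez<1$. Apply Theorem \ref{t1.2} with $\ez/2$ in place of $\ez$, $\sigma=0$ and
$p=n+9$. Take $n$ so large that $\lz_0<\ez$. By \eqref{morrey}, $u$ is continuous, and $u(0)=0$ by
symmetry. Let $N(\rho)=\sup_{D_\rho}|u|$. Then $\rho^{-\ez}N(\rho)\to\infty$ as $\rho\to0$. So there are
$\rho_j\to0$ such that $\rho^{-\ez}N(\rho)\le2\rho_j^{-\ez}N(\rho_j)$ for all $\rho\in[\rho_j,1]$. The
$p$-harmonic functions $u_j=u\circ\dz_{\rho_j}/N(\rho_j)$ satisfy
$$u_j(0)=0,\qquad\sup_D|u_j|=1,\qquad\sup_{D_R}|u_j|\le2R^\ez\quad\text{for }1\le R\le1/\rho_j .$$

Let $\eta$ be a cutoff function. Testing with $\eta^pu_j$ shows that $(u_j)$ is locally bounded in
$W^{1,p}_X$. By \eqref{morrey}, a subsequence converges locally uniformly. Testing the difference of the
equations for $u_i$ and $u_j$ with $\eta(u_i-u_j)$ gives
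$$\int\eta|Xu_i-Xu_j|^p\le C_\eta\sup_{{\rm supp}\,\eta}|u_i-u_j| .$$
So the gradients converge in $L^p_{\rm loc}$, and the limit is $p$-harmonic in $\rr^{n+4}$. It is not
constant, and it is bounded by $2R^\ez$ on $D_R$ for $R\ge1$. Its lift to $\G_n$ has the required
properties.

(ii) Fix $n\ge n_{1/2}$, and give $\G_n$ the left-invariant Riemannian metric for which \eqref{basis} is
orthonormal. Since $\G_n$ has polynomial growth, the Li--Yau estimates hold \cite{sc}. Let $p\ge n$, and
let $u$ be the solution constructed in the proof of Theorem \ref{t1.2}, with $\sigma=0$. It minimizes
$\int_D|Xw|^p$ in $u_1+W^{1,p}_{X,0}(D)$, where $u_1=\chi u_0$ is smooth and $\chi$ is as in the proof of
Theorem \ref{t3.1}. For $h\ge0$, put
$$\mathcal E_h(w)=\int_D\Big(|Xw|^2+(4h^2|\xi|^2+h^4)|\nz_zw|^2\Big)^{p/2}.$$
For $h>0$, let $u^h$ minimize $\mathcal E_h$ in the Euclidean Sobolev class $u_1+W^{1,p}_0(D)$. As before,
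$|u^h|\le\sup_D|u_1|$. For every $\phi\in C_c^\infty(D;\cc)$,
$$\mathcal E_0(u^h)\le\mathcal E_h(u^h)\le\mathcal E_h(u_1+\phi)\longrightarrow\mathcal E_0(u_1+\phi)
\qquad\text{as }h\to0 .$$
So $(u^h)$ is a minimizing family for $\mathcal E_0$, and $u^h\to u$ weakly in $W^{1,p}_X(D)$.

By \eqref{basis} and the argument of Lemma \ref{l2.1}, $U^h=u^h\circ\dz_h\circ\pi$ is $p$-harmonic for the
Riemannian metric on $\pi^{-1}(D_{1/h})$. It satisfies $|\nz U^h|\ge h|Xu^h|\circ\dz_h\circ\pi$. On the
Riemannian ball $B_{2R}$ about the identity, with $R\ge1$, we have $|\xi|\le2R$ and $|z|\le CR^3$. Hence
$B_{2R}\subset\pi^{-1}(D_{1/h})$ for $R=c/h$, if $c$ is a small constant and $h\le c$. Also, $B_R$ contains
the Carnot--Carath\'eodory ball of radius $R$. If \eqref{CY} held, then $|Xu^h|$ would be bounded,
uniformly in $h$, on a fixed neighborhood of the origin. The same would follow for $|Xu|$, contradicting
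\eqref{lower}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ca} L. Capogna, Regularity for quasilinear equations and 1-quasiconformal maps in Carnot
groups, Math. Ann. 313 (1999), 263--295.

\bibitem{ccz} L. Capogna, G. Citti and X. Zhong, Regularity theory of quasilinear elliptic and
parabolic equations in the Heisenberg group, arXiv:2212.10605.

\bibitem{cdg} L. Capogna, D. Danielli and N. Garofalo, An embedding theorem and the Harnack
inequality for nonlinear subelliptic equations, Comm. Partial Differential Equations 18 (1993),
1765--1794.

\bibitem{cg} L. Capogna and N. Garofalo, Regularity of minimizers of the calculus of variations in
Carnot groups via hypoellipticity of systems of H\"ormander type, J. Eur. Math. Soc. 5 (2003), 1--40.

\bibitem{cy} S.-Y. Cheng and S.-T. Yau, Differential equations on Riemannian manifolds and their
geometric applications, Comm. Pure Appl. Math. 28 (1975), 333--354.

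\bibitem{cm} G. Citti and S. Mukherjee, Regularity of quasi-linear equations with H\"ormander vector
fields of step two, Adv. Math. 408 (2022); arXiv:2110.04377.

\bibitem{cjks} T. Coulhon, R. Jiang, P. Koskela and A. Sikora, Gradient estimates for heat kernels and
harmonic functions, J. Funct. Anal. 278 (2020), 108398.

\bibitem{dg} E. De Giorgi, Un esempio di estremali discontinue per un problema variazionale di tipo
ellittico, Boll. Un. Mat. Ital. (4) 1 (1968), 135--137.

\bibitem{gn} N. Garofalo and D.-M. Nhieu, Isoperimetric and Sobolev inequalities for
Carnot--Carath\'eodory spaces and the existence of minimal surfaces, Comm. Pure Appl. Math. 49 (1996),
1081--1144.

\bibitem{hk} P. Haj\l asz and P. Koskela, Sobolev met Poincar\'e, Mem. Amer. Math. Soc. 145 (2000),
no. 688.

\bibitem{je} D. Jerison, The Poincar\'e inequality for vector fields satisfying H\"ormander's condition,
Duke Math. J. 53 (1986), 503--523.

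\bibitem{ji} R. Jiang, Gradient estimate for solutions to Poisson equations in metric measure spaces,
J. Funct. Anal. 261 (2011), 3549--3584.

\bibitem{krs} P. Koskela, K. Rajala and N. Shanmugalingam, Lipschitz continuity of Cheeger-harmonic
functions in metric measure spaces, J. Funct. Anal. 202 (2003), 147--173.

\bibitem{km} T. Kuusi and G. Mingione, Vectorial nonlinear potential theory, J. Eur. Math. Soc. 20
(2018), 929--1004.

\bibitem{ly} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156
(1986), 153--201.

\bibitem{ms} A. Mallick and S. Sil, Excess decay for quasilinear equations in the Heisenberg group and
consequences, arXiv:2410.00764.

\bibitem{me} T. Melcher, Hypoelliptic heat kernel inequalities on Lie groups, Stochastic Process. Appl.
118 (2008), 368--388.

\bibitem{mz} S. Mukherjee and X. Zhong, $C^{1,\alpha}$-regularity for variational problems in the
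Heisenberg group, Anal. PDE 14 (2021), 567--594.

\bibitem{nsw} A. Nagel, E. M. Stein and S. Wainger, Balls and metrics defined by vector fields I: Basic
properties, Acta Math. 155 (1985), 103--147.

\bibitem{ne} J. Ne\v cas, Example of an irregular solution to a nonlinear elliptic system with analytic
coefficients and conditions for regularity, in: Theory of Nonlinear Operators, Akademie-Verlag, Berlin,
1977, 197--206.

\bibitem{sc} L. Saloff-Coste, Analyse sur les groupes de Lie \`a croissance polyn\^omiale, Ark. Mat. 28
(1990), 315--331.

\bibitem{sy} V. \v Sver\'ak and X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals,
Proc. Natl. Acad. Sci. USA 99 (2002), 15269--15276.

\bibitem{to} P. Tolksdorf, On the Dirichlet problem for quasilinear equations in domains with conical
boundary points, Comm. Partial Differential Equations 8 (1983), 773--817.

\bibitem{uh} K. Uhlenbeck, Regularity for a class of non-linear elliptic systems, Acta Math. 138 (1977),
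219--240.

\bibitem{ur} N. N. Ural'tseva, Degenerate quasilinear elliptic systems, Zap. Nau\v cn. Sem. LOMI 7
(1968), 184--222.

\bibitem{zh} X. Zhong, Regularity for variational problems in the Heisenberg group, arXiv:1711.03284.

\end{thebibliography}
\end{document}
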